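# Large irreducible factors of Hecke polynomials, and a question of Buzzard

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the largest degree of the coefficient field of a level one eigenform of weight $k$ tends to infinity with $k$. We deduce this from a $p$-adic result: at fixed level prime to $p$, the $p$-adic coefficient fields of eigenforms can have arbitrarily large residue degree. This answers a question of Buzzard in the negative.

## 1. Introduction

Let $S_k=S_k(\mathrm{SL}_2(\mathbf Z))$, and let $T_{n,k}$ be the characteristic polynomial of $T_n$ on $S_k$. For a normalized eigenform $f$, let $K_f$ be its coefficient field. Put
$$d(k)=\max_{f\in S_k}[K_f:\mathbf Q].$$
Maeda's conjecture [HM] predicts that $T_{2,k}$ is irreducible, so that $d(k)=\dim S_k$.

**Previous results.** The conjecture has been verified for $k\le 14000$ [GM]. James–Ono [JO] and Conrey–Farmer–Wallace [CFW] transfer irreducibility from one Hecke polynomial to others of the same weight, but they must assume it for one.

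Unconditional growth of coefficient fields is known when the *level* grows. It was proved by Serre [Se] and made quantitative in [MS], [BM], [LS] and [BPR], among others. These results give no growth at level one. To my knowledge, it was not known that $d(k)$ is unbounded.

Locally, the opposite behaviour was expected. Buzzard [Bu, Question 4.4] asked whether, for fixed $N$ and $p\nmid N$, the $p$-adic coefficient fields of the eigenforms of level $N$ have bounded degree over $\mathbf Q_p$. A conjecture of Calegari and Emerton [CE, Conjecture 1.1] implies that they do. Kiming, Rustom and Wiese [KRW] discuss this implication, and note that even the boundedness of the residue degrees was open.

**New results.** Let $\log^*k$ be the number of times one must apply $\log$ to $k$ to obtain a number at most $1$.

**Theorem A.** *The degree $d(k)$ tends to infinity as $k\to\infty$ through even integers. More precisely:*

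1. *There is $c>0$ such that, for every even $k\ge16$, the polynomial $T_{2,k}$ has an irreducible factor over $\mathbf Q$ of degree at least $c\,2^{\log^*k}$.*
2. *For every $D$ there is $\delta>0$ such that, for all large even $k$, at least $\delta\dim S_k$ normalized eigenforms $f\in S_k$ satisfy $[K_f:\mathbf Q]\ge D$.*

The bound is unconditional and holds in all weights. It remains very far from the linear growth that Maeda's conjecture predicts.

For the local result, fix an embedding $\overline{\mathbf Q}\subset\mathbf C_p$ and consider the following hypothesis.

> **(H)** The prime $p\ge11$ does not divide $N$, and $k_0$ is even with $4\le k_0\le p-3$. The mod $p$ Galois representation $\bar r$ comes from an eigenform in $S_{k_0}(\Gamma_0(N))$. It is absolutely irreducible, and its restriction to a decomposition group at $p$ is reducible and nonsplit.

**Theorem B.** *Assume (H). There is a constant $C$ with the following property. For every $r\ge1$ there is an eigenform $f\in S_k(\Gamma_0(N))$, with residual representation $\bar r$ and with $\log^*k\le r+C$, such that the residue degree of $\mathbf Q_p(a_p(f))/\mathbf Q_p$ is divisible by $2^r$.*

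Hypothesis (H) holds for $N=1$, $p=17$ and the form $\Delta\in S_{12}$. Indeed, $\bar r$ is absolutely irreducible by [SD]. It is reducible at $17$ because $a_{17}(\Delta)=-6905934$ is prime to $17$. It is nonsplit because otherwise $\Delta$ would have a companion cusp form of level one and weight $6$ [Gr].

So Buzzard's question has a negative answer already at level one, and the conjecture of Calegari and Emerton fails. The weights in our examples are towers of exponentials.

**Method.** The main input is the ghost conjecture of Bergdall and Pollack [BP], proved under (H) by Liu, Truong, Xiao and Zhao [LTXZ2]. It gives the *valuations* of the $U_p$-eigenvalues. We extract information about their *residues*.

At a classical weight $k$, the $p$-new forms give the eigenvalues $\pm p^{(k-2)/2}$ with high multiplicity. Near that weight, this forces the reduction of the normalized characteristic series to be essentially a polynomial in $T^{-1}-T$. Hence the residue of an eigenvalue undergoes a quadratic substitution as the weight approaches $k$. We approach a nested sequence of classical weights, chosen so that each substitution is the tangent half-angle formula. After $n$ steps we obtain $\pm\tan(\pi/2^{n+2})$ modulo $p$.

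The role of the $p$-new multiplicities comes from [BP] and [LTXZ2], and Lemma 4 below is related to the Lagrange interpolation used in [LTXZ2]. An expression of the shape $T^{-1}-T$ also occurs in Ghate's zig-zag conjecture [Gh].

To reach all weights, we change the prime using Chebotarev's theorem. We then use the periodic factorization of Hecke polynomials modulo a prime studied in [CFW].

## 2. The characteristic series

Assume (H) throughout §§2–4. Let $v$ be the valuation on $\mathbf C_p$ with $v(p)=1$, and let $\mathcal O$ be its valuation ring. Write $a\sim b$ if $v(a/b-1)>0$. For a Laurent series $A=\sum A_jT^j$, put
$$v_\lambda(A)=\inf_j\,\bigl(v(A_j)+j\lambda\bigr).$$

We use two elementary facts repeatedly. First, $v(n)\le |n|/p$ for every nonzero integer $n$; here and below $|\cdot|$ is the real absolute value. Second, if $A\in\mathcal O\langle T,T^{-1}\rangle$ has nonzero reduction, then every zero of the reduction in $\overline{\mathbf F}_p^\times$ lifts to a zero of $A$, by Weierstrass preparation.

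For an integer $y\ge1$ put
$$k(y)=k_0+(p-1)(y-1),\qquad u(y)=\Big\lceil\frac y{p+1}\Big\rceil+\Big\lceil\frac{y-k_0}{p+1}\Big\rceil,\qquad h(y)=y-u(y).$$
Let $m=\dim S_{k_0}(\Gamma_0(N))_{\bar r}$. We are in the case $a=k_0-2$, $b=0$ of [LTXZ1, LTXZ2], and our $y$ is their $k_\bullet+1$. Their dimension formulas ([LTXZ1, §4], [LTXZ2]) read
$$\dim S_{k(y)}(\Gamma_0(N))_{\bar r}=m\,u(y),\qquad \dim S_{k(y)}(\Gamma_0(Np))_{\bar r}=2my.$$
Thus the $p$-new subspace has dimension $2m\,h(y)$.

Let $C_{\bar r}(w,t)$ be Coleman's characteristic series of $U_p$ on the $\bar r$-part of the overconvergent cusp forms. It has integral coefficients, and weight $k$ corresponds to $w=\exp(p(k-2))-1$. For $x\in\mathcal O$ put $w(x)=\exp(p(k(x)-2))-1$, and define
$$F(x,t)=C_{\bar r}(w(x),t)=\sum_{n\ge0}c_n(x)t^n,\qquad c_n\in\mathcal O\langle x\rangle,\quad c_0=1.$$
We have $v(w(x)-w(z))=v(p(x-z))$. So the coefficients of the ghost series have the same valuations as the polynomials
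$$g_n(x)=\prod_{z\ge1}\bigl(p(x-z)\bigr)^{\max(0,\;h(z)-|n-z|)}\in\mathbf Z[x].$$

**Proposition 1.**

(a) *For all $x\in\mathcal O$, the Newton polygon of $F(x,\cdot)$ is that of $\sum g_n(x)t^n$ stretched by $m$ in both directions. Thus, for all real $\lambda$,*
$$v_\lambda(F(x,\cdot))=m\min_{n\ge 0}\bigl(v(g_n(x))+n\lambda\bigr).$$

(b) *For $0\le i\le h(y)$, the value of the rational function $g_{y+i}/g_{y-i}$ at $y$ has valuation $i(k(y)-2)$.*

(c) *For each $y\ge 1$ there is an integer $\varepsilon$ such that $F$, as a function of two variables, vanishes to order at least $m\,h(y)\pm\varepsilon$ at $(y,\pm p^{-(k(y)-2)/2})$.*

*Proof.* Part (a) is the ghost theorem [LTXZ2, Theorem 1.3], once we check the slope zero parts. The ghost polygon has exactly one slope zero, since $g_0=g_1=1$ and $p\mid g_n$ for $n\ge2$. The number of zero slopes of $F(x,\cdot)$ is independent of $x$, so we may take $x=1$, that is, weight $k_0$. The slope zero forms are then classical, and all classical forms are $p$-old. The $m$ eigenvalues of $T_p$ are units, because $\bar r$ is reducible at $p$ (Fontaine's theorem; see [Ed]). So there are exactly $m$ zero slopes.

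Part (b) is the ghost duality of [LTXZ1, §4].

For (c), put $k=k(y)$. On the $p$-new subspace, $U_p^2=p^{k-2}$. So $U_p$ is diagonalizable there, and we write $m\,h(y)\pm\varepsilon$ for the dimensions of its eigenspaces for $\pm p^{(k-2)/2}$. Near either point in (c), $F$ is a unit times $\det(1-tU(x))$, where $U(x)$ is the finite matrix of $U_p$ on a family of forms of bounded slope [Co2]. A determinant vanishes at a point to order at least the corank of the matrix there. ∎

Taking second differences of the exponents in $g_n$ gives, for $n\ge1$,
$$\frac{g_{n+1}g_{n-1}}{g_n^2}=\frac{e_n(x)}{p^2(x-n)^2},\qquad e_n(x)=\prod_{u(z)=n}p(x-z)\prod_{2z-u(z)=n}p(x-z).\tag{1}$$
The first product has $k_0$ or $p+1-k_0$ factors, and the second has at most one. Hence **$e_n$ has between $4$ and $p$ factors**.

Fix an integer $H_0$, sufficiently large in terms of $p$ and $m$. For an integer $H\ge H_0$ put
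$$L=L(H)=\lceil 3\log_pH\rceil.$$
Call a positive integer $y$ **$H$-good** if $h(y)>4H$ and $v(z-y)<L$ for every zero $z$ of every $e_n$ with $|n-y|\le4H$.

**Lemma 2.** *For every $R\ge H_0$ there is a positive integer $y_0=O(R)$ such that $y$ is $H$-good whenever $H_0\le H\le R$ and $0\le y-y_0\le H$.*

*Proof.* Let $p^B$ be the least power of $p$ exceeding $21pR$. Choose $y_0\in[p^B,2p^B)$ with $2(p-1)y_0\equiv1\pmod{p^B}$. Then $h(y)\ge y/2>4H$.

Let $z$ be a zero of $e_n$ with $|n-y|\le4H$. Since $|u(z)-2z/(p+1)|<2$, either $2(z-y)$ or $-2p(z-y)$ equals $(p-1)y_0+c$ for an integer $c$ with $|c|\le10pH$. As $0<|1+2c|<p^B$, we obtain
$$v(z-y)\le v(1+2c)\le\log_p(21pH)<L.\qquad∎$$

## 3. The series near one classical weight

Fix $H\ge H_0$ and an $H$-good integer $y$. Write $h=h(y)$, $k=k(y)$ and $s=x-y$. Let $\mathbf D$ be the disc $v(s)\ge L$.

### Normalization

The function $s\,g_{y+1}/g_y$ is regular and nonzero at $y$. Define $Z\in\mathbf Q(x)$ to be the constant multiple of it with
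$$Z(y)=p^{(k-2)/2}.$$
For $i\ge-y$ define $\gamma_i\in\mathbf Q(x)$ by
$$g_{y+i}/g_y=\gamma_i\,Z^i\,s^{-|i|}.\tag{2}$$
Then $\gamma_0=1$, and $\gamma_1$ is a nonzero rational constant. By (1),
$$\frac{\gamma_{i+1}\gamma_{i-1}}{\gamma_i^2}=q_{y+i},\qquad\text{where}\quad q_y=\frac{e_y}{p^2},\qquad q_n=\frac{e_n}{p^2(x-n)^2}\quad(n\ne y).$$

Since $y$ is $H$-good and $4H<p^L$, the function $q_n$ has no zero or pole in $\mathbf D$ when $|n-y|\le4H$. Therefore
$$\gamma_i(x)\sim\gamma_i(y)\qquad(x\in\mathbf D,\ |i|\le4H).\tag{3}$$
By Proposition 1(b), we may define integers
$$b_i=v(\gamma_i(y))=v(\gamma_{-i}(y))\qquad(0\le i\le4H).$$
Here $b_0=0$ and $2b_1=v(q_y(y))\ge2$.

We must stay away from the other integers in $\mathbf D$. For $c\in\{4,8\}$ put
$$\Omega_c=\{x\in\mathbf D\setminus\{y\}:\ v(x-z)\le|z-y|/c\ \text{ for all integers }z\ne y\}.$$
These sets contain no integers, and $\Omega_8\subset\Omega_4$. Every $x\in\mathbf D\setminus\{y\}$ with $v(x-y)\notin\mathbf Z$ lies in $\Omega_8$, because then $v(x-z)\le v(y-z)\le|z-y|/p$.

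**Lemma 3.** *For $x\in\Omega_4$ and all $i\ge -y$, we have $v(\gamma_i(x))\ge i^2/2$. Moreover,*
$$i\le b_i-b_{i-1}\le ipL\qquad(1\le i\le4H).$$

*Proof.* For $i\ge1$,
$$\gamma_{\pm i}/\gamma_{\pm(i-1)}=\gamma_{\pm1}\prod_{a=1}^{i-1}q_{y\pm a}.\tag{4}$$
Let $x\in\Omega_4\cup\{y\}$. Then $v(\gamma_{\pm1}(x))=b_1\ge1$, and $v(q_n(x))\ge2-2v(x-n)$ for $n\ne y$.

Suppose $I=i-1\ge1$, and let $a_0\in[1,I]$ maximize $v(x-y\mp a)$. The maximum is at most $I/4$. For $a\ne a_0$ we have $v(x-y\mp a)\le v(a-a_0)$. So
$$\sum_{a=1}^Iv(x-y\mp a)\le\frac I4+v\bigl((a_0-1)!\,(I-a_0)!\bigr)\le\frac I4+\frac I{p-1}\le\frac I2.$$
Thus (4) has valuation at least $1+2I-I=i$ at $x$. This gives both lower bounds. The upper bound follows from (4), since $v(q_n(y))\le v(e_n(y))\le pL$ for $|n-y|\le4H$. ∎

Define the normalized series
$$\Phi(x,T)=\frac{F(x,T/Z(x))}{g_y(x)^m\,(T/Z(x))^{my}}=\sum_{j\ge-my}\varphi_j(x)T^j.$$
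Each $\varphi_j$ is meromorphic on $\mathbf D$ with finitely many poles, all at integers. Its pole at $y$ has order at most $mh$.

Let $x\in\Omega_4$ and $\nu=v(x-y)$. Proposition 1(a) and (2) give
$$v_\lambda(\Phi(x,\cdot))=m\min_{i\ge-y}\bigl(v(\gamma_i(x))-|i|\nu+i\lambda\bigr).$$
By Lemma 3,
$$v_\lambda(\Phi(x,\cdot))\ge-\tfrac m2(\nu+|\lambda|)^2.\tag{5}$$
If $\nu\le H$ and $|\lambda|\le H$, the terms with $|i|>4H$ are positive, while the term with $i=0$ is zero. In this range, (3) therefore gives the exact formula
$$v_\lambda(\Phi(x,\cdot))=W(\nu+|\lambda|),\qquad\text{where}\quad W(\mu)=m\min_{0\le i\le4H}(b_i-i\mu)\le0.\tag{6}$$

### Removing the other poles

Let $\psi_j$ be $\varphi_j$ minus its principal parts at all poles in $\mathbf D\setminus\{y\}$. On $\mathbf D\setminus\{y\}$ we can expand
$$\psi_j(x)=\sum_{i\le mh}a_{ij}\,s^{-i}.$$
For $i>0$, the number $a_{ij}$ is also the coefficient of $s^{-i}$ in the Laurent expansion of $\varphi_j$ at $y$.

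**Lemma 4.** *For $x\in\Omega_8$, $|\lambda|\le H$ and all $j$,*
$$v\bigl(\varphi_j(x)-\psi_j(x)\bigr)+j\lambda\ge1.$$

*Proof.* For an integer $z\in\mathbf D\setminus\{y\}$ put
$$\nu_z=v(z-y),\qquad \rho_z=|z-y|/4,\qquad B_z=\{x':v(x'-z)\ge\rho_z\}.$$
Since $\rho_z>\nu_z$, the disc $B_z$ lies in the circle $v(x'-y)=\nu_z$. Each $B_z$ is contained in a maximal member of this family, and distinct maximal members are disjoint. It therefore suffices to bound the sum $P$ of the principal parts of $\varphi_j$ at the poles in one maximal disc $B_z$.

Choose a rational nonintegral $\rho\in(\nu_z,\rho_z)$ so close to $\rho_z$ that $\varphi_j$ has no poles with $\rho\le v(x'-z)<\rho_z$. We claim that the circle $v(x'-z)=\rho$ lies in $\Omega_4$. On this circle, $v(x'-z')=\min(\rho,v(z-z'))$ for every integer $z'$. So if $x'$ belonged to some $B_{z'}$, that disc would strictly contain $B_z$, contrary to maximality. For integers $z'\notin\mathbf D$, we have $v(x'-z')=v(y-z')\le|z'-y|/p$. This proves the claim.

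The function $P=\sum_{n\ge1}\pi_n(x-z)^{-n}$ is the negative part of the Laurent expansion of $\varphi_j$ on this circle. Apply (5) and Cauchy's inequalities, and let $\rho\to\rho_z$. We get
$$v(\pi_n)-n\rho_z+j\lambda\ge-\tfrac m2(\nu_z+H)^2.$$
For $x\in\Omega_8$ we have $v(x-z)\le\rho_z/2$. Hence
$$v(P(x))+j\lambda\ \ge\ \frac{\rho_z}2-\frac m2(\nu_z+H)^2\ \ge\ \frac{p^{\nu_z}}8-\frac m2(\nu_z+H)^2.$$
The right side is at least $1$, because $p^{\nu_z}\ge p^L\ge H^3$ and $H\ge H_0$. ∎

Combine Lemma 4 with (6), and apply Cauchy's inequalities on the circles $v(s)=\nu$ with $\nu\in\mathbf Q\setminus\mathbf Z$. By continuity in $\nu$,
$$v(a_{ij})-i\nu+j\lambda\ \ge\ W(\nu+|\lambda|)\qquad(L\le\nu\le H,\ |\lambda|\le H).\tag{7}$$
At an interior point of this rectangle, the left side tends to infinity as $|i|+|j|\to\infty$, as one sees by applying (7) at nearby points. This justifies the termwise reductions below.

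### The quadratic substitution

**Proposition 5.** *Let $\mu$ be an integer with $pL<\mu<H$, and let $\sigma\in\{1,\dots,p-1\}$. Say that $\tau\in\overline{\mathbf F}_p^\times$ **occurs at** $(\mu,\sigma)$ if, for every $x\in\Omega_8$ with $x-y\sim\sigma p^\mu$, the series $\Phi(x,\cdot)$ has a unit zero with residue $\tau$.*

(a) *At least one of $1$ and $-1$ occurs at $(\mu,\sigma)$.*

(b) *Suppose that $\Phi(x_0,\xi)=0$, where $x_0\in\Omega_8$ and $L<v(x_0-y)<\mu$. Suppose also that $(x_0-y)\xi/p^\mu$ is a unit, with residue $\beta$. Then every $\tau\in\overline{\mathbf F}_p$ satisfying*
$$\sigma\tau=\beta(1-\tau^2)$$
*occurs at $(\mu,\sigma)$.*

*Proof.* Put $\alpha_{ij}=a_{ij}\,p^{-i\mu-W(\mu)}$. Applying (7) at $(\mu-\delta,\pm\delta)$ gives
$$v(\alpha_{ij})+\delta(i\pm j)\ge0\qquad(0\le\delta\le\mu-L).\tag{8}$$
So $\alpha_{ij}\in\mathcal O$, and its residue $\bar\alpha_{ij}$ vanishes unless $|j|\le i$. Since $\mu>pL\ge b_1$, we have $W(\mu-1)>W(\mu)$. Then (7) at $(\mu-1,0)$ shows that $\bar\alpha_{00}=0$. Thus only indices $i>0$ contribute to the reduction.

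For $i>0$ let $A_i(T)=\sum_j\alpha_{ij}T^j$. This is a constant multiple of the coefficient of $s^{-i}$ in the expansion of $\Phi$ at $s=0$.

Since $Z(y)=p^{(k-2)/2}$, Proposition 1(c) shows that the analytic function $s^{mh}\Phi$ vanishes to order at least $mh\pm\varepsilon$ at $(s,T)=(0,\pm1)$. Taking the coefficient of $s^{mh-i}$, we find that $A_i$ vanishes to order at least $i\pm\varepsilon$ at $T=\pm1$. The same holds for its reduction $\bar A_i$, since division by $T\mp1$ preserves integrality.

But $T^i\bar A_i$ is a polynomial of degree at most $2i$. It is therefore zero if $i<|\varepsilon|$, and in every case
$$\bar A_i(T)=\bar\alpha_{i,-i}\,T^{-i}(1-T)^{i+\varepsilon}(1+T)^{i-\varepsilon}.\tag{9}$$

Define the polynomial $Q(X)=\sum_{i>0}\bar\alpha_{i,-i}X^i$. Let $x\in\Omega_8$ with $x-y\sim\sigma p^\mu$. By (6), the series $p^{-W(\mu)}\Phi(x,T)$ is integral with nonzero reduction. By Lemma 4 and (9), this reduction is
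$$\sum_{i>0}\sigma^{-i}\bar A_i(T)=\Big(\frac{1-T}{1+T}\Big)^{\varepsilon}\,Q\Big(\frac{1-T^2}{\sigma T}\Big).\tag{10}$$
Every zero of (10) in $\overline{\mathbf F}_p^\times$ thus occurs at $(\mu,\sigma)$. By (9), there is a zero at $1$ if $\varepsilon\ge0$, and at $-1$ otherwise. This proves (a).

For (b), put $\delta=v(\xi)$. Then $v(x_0-y)=\mu-\delta$ and $0<\delta<\mu-L$. By Lemma 4, the equation $\Phi(x_0,\xi)=0$ implies that
$$\sum_{i,j}p^{-W(\mu)}a_{ij}\,(x_0-y)^{-i}\xi^j$$
has positive valuation. Its $(i,j)$ term has valuation $v(\alpha_{ij})+\delta(i+j)$. By (8), this affine function of $\delta$ is nonnegative on $[0,\mu-L]$. It can vanish at an interior point only if $v(\alpha_{ij})=0$ and $j=-i$. Reducing the sum therefore gives $Q(1/\beta)=0$.

If $\sigma\tau=\beta(1-\tau^2)$, then $\tau\ne0,\pm1$ and $(1-\tau^2)/(\sigma\tau)=1/\beta$. So $\tau$ is a zero of (10). ∎

## 4. Proof of Theorem B

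A **stage** is a tuple $(y,H,\mu,\sigma,\tau)$ in which $y$ is $H$-good, $\mu$ and $\sigma$ are as in Proposition 5, and $\tau$ occurs at $(\mu,\sigma)$ for the series $\Phi$ attached to $(y,H)$.

**Lemma 6.** *Let $(y,H,\mu,\sigma,\tau)$ be a stage. Put $d=\sigma p^\mu$, $y'=y+d$ and $H'=d^2$. Then $H+d\le H'\le p^{2H}$. If $y'$ is $H'$-good, there is a stage $(y',H',\mu',\sigma',\tau')$ with*
$$\tau=\frac{2\tau'}{1-\tau'^2}.$$

*Proof.* The bounds on $H'$ follow from $H^3\le p^L<d<p^H$. We use primes for the objects of §3 attached to $(y',H')$. Note that $6\mu\le L'\le6\mu+6$.

Choose $x_0$ with $v(x_0-y')=L'+\frac12$. Then $x_0\in\Omega_8'$ and $x_0-y\sim d$.

We check that $x_0\in\Omega_8$ as well. Let $z\ne y$ be an integer. If $v(z-y)<\mu$, then $v(x_0-z)=v(z-y)\le|z-y|/p$. Otherwise $|z-y|\ge p^\mu$, and
$$v(x_0-z)\le L'+\tfrac12\le6\mu+7\le|z-y|/8.$$

By the definition of a stage, $F(x_0,\cdot)$ has a zero $t_0$ such that $Z(x_0)t_0$ is a unit with residue $\tau$. Then $\xi=Z'(x_0)t_0$ is a zero of $\Phi'(x_0,\cdot)$.

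To compare the two normalizations, apply (2) at $y$ and at $y'$:
$$\frac{\gamma_1Z}{x-y}=\frac{g_{y+1}}{g_y}=\frac{\gamma'_{1-d}}{\gamma'_{-d}}\,(x-y')\,Z'.$$
Evaluating at $x_0$ and using (3) for $y'$, we obtain
$$(x_0-y')\,\xi\ \sim\ c\,Z(x_0)t_0,\qquad c=\frac{\gamma_1\,\gamma'_{-d}(y')}{d\,\gamma'_{1-d}(y')}\in\mathbf Q^\times.\tag{11}$$

Define the integer
$$\mu'=v(c)=b_1+(b'_d-b'_{d-1})-\mu.$$
Since $0<b_1<\mu$, Lemma 3 gives $d-\mu\le\mu'\le dpL'$. Also
$$pL'\le p(6\mu+6)<p^\mu-\mu\le d-\mu.$$
It follows that $pL'<\mu'<d^2=H'$.

Because $c$ is rational, we can choose $\sigma'\in\{1,\dots,p-1\}$ with $\sigma'\equiv2c/p^{\mu'}\pmod p$. By (11), Proposition 5(b) applies at $y'$ with $\beta=\sigma'\tau/2$. So any solution $\tau'\in\overline{\mathbf F}_p$ of $2\tau'=\tau(1-\tau'^2)$ occurs at $(\mu',\sigma')$. ∎

### Iteration

Let $2^\kappa$ be the exact power of $2$ dividing $p^2-1$. Given $r\ge1$, put $n=r+\kappa-1$. Define $R_0=H_0$ and $R_{i+1}=p^{2R_i}$. Take $y_0$ from Lemma 2 with $R=R_n$.

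Proposition 5(a) gives a stage $(y_0,H_0,pL(H_0)+1,1,\tau_0)$ with $\tau_0=\pm1$. Apply Lemma 6 repeatedly to obtain stages $(y_i,H_i,\mu_i,\sigma_i,\tau_i)$ for $0\le i\le n$. Inductively, $H_i\le R_i$ and $0\le y_i-y_0\le H_i$. So Lemma 2 supplies the goodness required at each step.

Fix $\iota\in\mathbf F_{p^2}$ with $\iota^2=-1$. The points $\pm\iota$ are fixed by $\tau\mapsto2\tau/(1-\tau^2)$, so no $\tau_i$ equals $\pm\iota$. Put
$$\zeta_i=\frac{1+\iota\tau_i}{1-\iota\tau_i}.$$
Then $\zeta_0=\pm\iota$ and $\zeta_{i+1}^2=\zeta_i$. Hence $\zeta_n$ has order $2^{n+2}$.

Let $D=[\mathbf F_p(\tau_n):\mathbf F_p]$. Since $\zeta_n\in\mathbf F_{p^{2D}}$, we have
$$n+2\le v_2(p^{2D}-1)=\kappa+v_2(D).$$
Therefore
$$2^{r+1}\ \text{ divides }\ [\mathbf F_p(\tau_n):\mathbf F_p].\tag{12}$$

### Passage to a classical weight

Write the last stage as $(y,H,\mu,\sigma,\tau)$, and put
$$x=y+\sigma p^\mu+\tfrac12p^{\mu+1}\in\mathbf Q\cap\mathbf Z_p.$$
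Then $x-y\sim\sigma p^\mu$. To see that $x\in\Omega_8$, it suffices as before to consider integers $z$ with $|z-y|\ge p^\mu$. For these, $2(x-z)$ is a nonzero integer of absolute value at most $4p|z-y|$. So
$$v(x-z)\le\log_p(4p|z-y|)\le|z-y|/8.$$

Thus $F(x,\cdot)$ has a zero $t$ such that $Z(x)t$ is a unit with residue $\tau$. Since $Z(x)\in\mathbf Q^\times$, the number $\lambda=v(Z(x))=-v(t)$ is an integer, and the residue of $p^\lambda t$ lies in $\mathbf F_p^\times\tau$.

We have $\lambda\ge0$, since $F$ is integral with constant term $1$. By (2),
$$\lambda\le\mu+v(g_{y+1}(x))=O(y^3).$$
Indeed, $g_{y+1}$ has $O(y^2)$ linear factors, each of valuation $O(\log y)$ at $x$.

Put $M=m(\lambda+1)^2$. Choose an integer $X\in[p^M,2p^M)$ with $X\equiv x\pmod{p^M}$. We claim that
$$v\bigl(c_j(X)-c_j(x)\bigr)>j\lambda\qquad\text{for all }j.\tag{13}$$
For $j\le m(\lambda+1)$, this holds because $c_j\in\mathcal O\langle x\rangle$ and $M>j\lambda$. For larger $j$, note that (1) gives $\deg g_i\ge i(i-1)$, and hence $v(g_i)\ge i(i-1)$ on $\mathcal O$. Proposition 1(a) then gives $v(c_j)\ge j(j/m-1)>j\lambda$ on $\mathcal O$. This proves (13).

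Since $v_{-\lambda}(F(x,\cdot))\le0$, it follows that $F(x,p^{-\lambda}T)$ and $F(X,p^{-\lambda}T)$ have the same nonzero reduction after a common scaling. So $F(X,\cdot)$ has a zero $1/\alpha$ such that $v(\alpha)=\lambda$ and the residue field of $\mathbf Q_p(\alpha)$ contains $\tau$.

Put $k=k(X)$. Since $\lambda<k-1$, Coleman's classicality theorem [Co1] shows that $\alpha$ is an eigenvalue of $U_p$ on $S_k(\Gamma_0(Np))_{\bar r}$. By (12), $\alpha\notin\mathbf Q_p$, so it is not one of the $p$-new eigenvalues $\pm p^{(k-2)/2}$. Hence
$$a_p(f)=\alpha+p^{k-1}/\alpha$$
for an eigenform $f\in S_k(\Gamma_0(N))_{\bar r}$. The extension $\mathbf Q_p(\alpha)/\mathbf Q_p(a_p(f))$ has degree at most $2$. By (12), the residue degree of $\mathbf Q_p(a_p(f))$ is divisible by $2^r$.

Finally, $y=O(R_n)$, so $k\le\exp(O(R_n^6))$. The recursion for $R_i$ gives $\log^*R_n\le n+O(1)$. Thus $\log^*k\le r+O(1)$, which proves Theorem B. ∎

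## 5. Proof of Theorem A

### Changing the prime

Given $r$, apply Theorem B with $p=17$ and $N=1$. We obtain an eigenform $f\in S_{k_1}$ with $\log^*k_1\le r+O(1)$. Let $P$ be the minimal polynomial of $a=a_{17}(f)$ over $\mathbf Q$, and let $E$ be its splitting field.

Choose an element $\mathrm{Fr}$ of the decomposition group at $17$ in $\mathrm{Gal}(E/\mathbf Q)$ that induces Frobenius on the residue field. If $\mathrm{Fr}^j$ fixes $a$, then it fixes the residue field of $\mathbf Q_{17}(a)$, so $2^r\mid j$. Hence $\mathrm{Fr}$ has a cycle of length at least $2^r$ on the roots of $P$.

Put $M=204\,|\mathrm{disc}\,P|$. By Chebotarev's theorem, there is a prime $\ell\nmid M$ whose Frobenius class in $E$ contains $\mathrm{Fr}$. In particular $\ell\ne2,3,17$, and $P\bmod\ell$ has a root $\bar a$ of degree at least $2^r$ over $\mathbf F_\ell$.

We can bound $\ell$. The polynomial $P$ has degree at most $k_1$, and its roots have size $\exp(O(k_1))$. So $\log M=O(k_1^3)$. The field $E(e^{2\pi i/M})$ has degree at most $M\cdot k_1!$ and is ramified exactly at the primes dividing $M$. Its discriminant is therefore at most $\exp\exp(O(k_1^3))$ in absolute value.

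By [LMO], each Frobenius class of a Galois number field contains an unramified prime bounded by an absolute power of the discriminant. We may thus take $\ell\le\exp\exp(O(k_1^3))$, and then
$$\log^*(k_1+\ell^2)\le r+O(1).\tag{14}$$

### Reaching all weights

Let $\overline S_k=S_k(\mathbf Z)\otimes\overline{\mathbf F}_\ell$, regarded as a space of $q$-expansions. Reducing $f$ at a suitable prime above $\ell$ gives $\bar f=q+\cdots\in\overline S_{k_1}$ with $T_{17}\bar f=\bar a\bar f$.

We recall two standard facts [SD]. Multiplication by $E_{\ell-1}\equiv1$ gives a $T_{17}$-equivariant inclusion $\overline S_k\subset\overline S_{k+\ell-1}$. The operator $\theta=q\,d/dq$ maps $\overline S_k$ to $\overline S_{k+\ell+1}$ and satisfies $T_{17}\theta=17\,\theta T_{17}$.

Every even $k\ge k_1+\ell^2$ can be written as
$$k=k_1+i(\ell-1)+j(\ell+1)\qquad\text{with } i,j\ge0.$$
Then $\theta^j\bar f$ is a nonzero element of $\overline S_k$ with $T_{17}$-eigenvalue $17^j\bar a$. This eigenvalue has the same degree over $\mathbf F_\ell$ as $\bar a$. So $T_{17,k}$ has an irreducible factor of degree at least $2^r$ modulo $\ell$, and hence also over $\mathbf Q$.

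By (14), for all large even $k$ we may take $r=\log^*k-O(1)$. Since $d(k)\ge 1$ for every even $k\ge16$, there is $c>0$ with
$$d(k)\ge c\,2^{\log^*k}\qquad(k\ge16\text{ even}).\tag{15}$$

### A positive proportion

Fix $r$ with $2^r\ge D$, and fix an even residue class modulo $\ell-1$. We have constructed a nonzero $\bar g\in\overline S_{k_2}$, with $k_2$ in this class, whose $T_{17}$-eigenvalue $\bar b$ has degree at least $D$ over $\mathbf F_\ell$.

The forms $\bar g(q^{\ell^e})\in\overline S_{k_2\ell^e}$, for $e\ge0$, are linearly independent and have the same eigenvalue. Their weights all lie in the given class. So the multiplicity of $\bar b$ as a root of $T_{17,k}\bmod\ell$ is unbounded as $k$ runs through the class.

The successive quotients $T_{17,k+\ell-1}/T_{17,k}$, taken modulo $\ell$, are polynomials and are periodic in $k$ for large $k$ ([J]; [CFW, Proposition 1]). Hence $\bar b$ is a root of a positive proportion of them, and its multiplicity in $T_{17,k}\bmod\ell$ is $\gg k$.

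Every eigenform whose $T_{17}$-eigenvalue reduces to $\bar b$ has a coefficient field of degree at least $D$. There are finitely many residue classes, so part 2 of Theorem A follows.

### The operator $T_2$

Part 1 follows from (15) and the next lemma. Its key step, that these Galois representations are determined by their restriction at $2$, is due to Chenevier [Ch].

**Lemma 7.** *Distinct normalized eigenforms in $S_k$ have distinct coefficients $a_2$. Consequently $K_f=\mathbf Q(a_2(f))$.*

*Proof.* The $2$-adic representation $\rho_f$ has trivial semisimplified reduction [Ta]. So it factors through the Galois group $G$ of the maximal pro-$2$ extension of $\mathbf Q$ unramified outside $\{2,\infty\}$. The Frattini quotient of $G$ is $\mathrm{Gal}(\mathbf Q(\sqrt{-1},\sqrt2)/\mathbf Q)$, and $2$ is totally ramified in this field. A decomposition group at $2$ therefore surjects onto $G$.

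The restriction of $\rho_f$ to this decomposition group is crystalline. With suitable conventions, its filtered module has jumps $0,k-1$ and Frobenius polynomial $X^2-a_2(f)X+2^{k-1}$ [Sa]. These data determine its semisimplification:

- If $a_2(f)$ is a unit, the semisimplification is a sum of two characters determined by $k$ and the unit root.
- Otherwise, weak admissibility shows that a generator $e$ of the filtration line is not an eigenvector of the crystalline Frobenius $\varphi$. The filtered module is then determined in the basis $e,\varphi e$.

Thus $k$ and $a_2(f)$ determine the trace of $\rho_f$ on $G$, and hence determine $f$. Applying this to the Galois conjugates of $f$ gives the last assertion. ∎

This completes the proof of Theorem A. Lemma 7 also gives a statement asked for at the end of [CFW]: if $T_{n,k}$ is irreducible for some $n$, then $T_{2,k}$ is irreducible.
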